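# Brownian motion of a particle coupled to an ideal gas, at arbitrary mass and density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle of mass $M$ that interacts, through a radial potential of finite range, with an infinite ideal gas in equilibrium in $\mathbb R^d$. The motion is Newtonian, and only the initial condition is random. We prove that, for $d\ge3$, the diffusively rescaled trajectory converges to a nondegenerate Brownian motion. The mass, the density and the potential are fixed, and none of them is assumed small or large. The proof adapts the regeneration method introduced by Bérard and Ramírez for an infection front in a Poisson field of random walks.

## 1. Introduction

A particle of mass $M>0$, the *molecule*, moves in $\mathbb R^d$ among infinitely many point particles of mass $1$, the *atoms*. Atoms do not interact with each other. The equations of motion are
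$$M\ddot Q=\sum_i\nabla\Phi(q_i-Q),\qquad \ddot q_i=-\nabla\Phi(q_i-Q).\tag{1}$$
We write $V=\dot Q$. The system starts in equilibrium at temperature $1$: $Q_0=0$, the velocity $V_0$ has the centered Gaussian density $\pi$ with covariance $M^{-1}I$, and the positions and velocities of the atoms form an independent Poisson process with intensity $\rho e^{-\Phi(x)}\varphi(v)\,dx\,dv$. Here $\rho>0$ and $\varphi$ is the standard Gaussian density.

We assume that $\Phi(x)=\phi(|x|)$ is $C^2$ and vanishes for $|x|\ge1$, and that for some $p\ge3$
$$|\phi'(r)|\ge c(1-r)^{p-1},\qquad|\phi''(r)|\le C(1-r)^{p-2}\qquad\text{for $r<1$ close to }1.\tag{2}$$
An example is $\Phi(x)=\lambda(1-|x|^2)_+^3$ with any real $\lambda\ne0$. Attractive potentials, which have bound states, are allowed.

This model and its hard-core version are known as the Rayleigh gas. Whether the molecule performs a Brownian motion on large scales is a classical question; see the survey of open problems [20]. The difficulty is memory: an atom may come back, and the past trajectory of the molecule restricts the atoms that can arrive later. The available results are of three kinds.

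- In dimension one, with hard collisions and equal masses, the Brownian limit was proved by Harris [9] and Spitzer [18]. For unequal masses, variance bounds were obtained in [17, 19].
- Ergodic properties are known for some variants in which the molecule is confined [5, 8].
- Markov processes have been derived in scaling limits that suppress the memory. These include the heavy-mass limit for hard collisions [10, 7, 3] and for smooth potentials [11], the Boltzmann–Grad limit [2, 14], and, most recently, a mean-field limit [4].

To our knowledge, none of the published results gives a central limit theorem at fixed parameters when $d\ge2$. We prove the following.

**Theorem 1.** *Let $d\ge3$, $M>0$, $\rho>0$, and let $\Phi$ be as above. There exists $0<\sigma^2<\infty$ such that, as $\varepsilon\to0$, the process $(\varepsilon^{1/2}Q_{t/\varepsilon})_{t\ge0}$ converges in law to a Brownian motion with covariance $\sigma^2I$.*

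Our starting point is an idea of Bérard and Ramírez [1]. Trajectories are extended to negative times and are split into red ones, which have already interacted, and blue ones. Given the past, the blue trajectories are Poisson, conditioned to avoid that past. One then looks for *separation times*, at which both the red trajectories and this conditioning can be forgotten.

In [1], such times are provided by the ballistic motion of the front. The molecule has no drift, and we proceed differently.

- We show that a fast molecule slows down. Very fast atoms are therefore almost never met twice.
- We count the passages of these atoms both forward and backward in time, in the spirit of Lyons and Zheng [13]. Comparing the two counts shows that the molecule equilibrates relative to the rest of the gas. This produces separation times.
- From a separation time, the molecule has a chance to move to a random location, where the red atoms are unlikely to find it.

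The first point uses that a fast molecule passes through the atoms, so hard cores are not covered. The last point uses transience, so $d\le2$ is not covered either.

Section 2 constructs the process. Section 3 defines the separation times and derives Theorem 1 from a tail estimate on them. That estimate is proved in Section 4.

## 2. Formal construction of the process

### 2.1. Reference probability

Let $\omega_t=\{(q_i(t)-Q_t,\dot q_i(t))\}$ be the gas seen from the molecule. An atom is *in range* if it is within distance $1$ of the molecule. Put $\mu=\rho\varphi(v)\,dx\,dv$ and $\mu_\Phi=e^{-\Phi}\mu$. Constants $c,C$ may depend on $d,M,\rho,\Phi$.

**Proposition 1.** *Almost surely, (1) has a unique solution on $\mathbb R$ with $V$ locally bounded. The process $(V_t,\omega_t)$ is stationary. Its law $\mathbb P$ is invariant under orthogonal maps, and under time reversal with a change of sign of all velocities.*

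*Proof.* If $|V|\le K$ on $[-t,t]$, only atoms whose free trajectories come within distance $1+Kt$ of the origin can interact. These form a set of finite $\mu$-measure, which gives uniqueness.

On a large torus, the dynamics preserves the Gibbs measure. Hence $\mathbb E\sup_{[-t,t]}|V|\le\mathbb E|V_0|+2t\,\mathbb E|\dot V_0|$ is bounded uniformly in the size of the torus. The torus and the infinite system can therefore be coupled so that they agree on $[-t,t]$, near the molecule, with probability tending to $1$. This gives existence and the invariance properties. ∎

By Jensen's inequality, every deterministic time average of $|V_t|$ has Gaussian tails, with uniform constants.

### 2.2. Red and blue atoms

We identify $z=(x,v)$ with the *line* $t\mapsto x+tv$. For a path $\gamma$ and an interval $I$, let $\Gamma_r(\gamma,I)$ be the set of lines that come within distance $r$ of $\gamma$ during $I$. Set $\Gamma(I)=\Gamma_1(Q,I)$.

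An atom is *red* at time $t$ if it has been in range at some time up to $t$, and *blue* otherwise. Let $\mathcal F_t$ be generated by the velocity of the molecule and the relative trajectories of the red atoms up to time $t$. The following is the analogue of Proposition 5 of [1].

**Proposition 2.** *Let $I\ni0$ be a closed interval.*

(a) *Given $V_0$ and $\omega_0\cap\Gamma(I)$, the other atoms are Poisson with intensity $\mu$ on $\Gamma(I)^c$.*

(b) *Blue atoms enter the range at time $t$, at the point $x$ of the unit sphere and with velocity $v$, with predictable intensity*
$$\rho\varphi(v)\,((V_t-v)\cdot x)_+\,dt\,dx\,dv,$$
*restricted to lines that have not been in range before. The same holds if the history starts at a finite time. For velocities in a given set, it also holds after revealing all blue atoms with other velocities.*

(c) *For deterministic $f$ and $I=[0,t]$, $[-t,0]$ or $(-\infty,0]$,*
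$$\mathbb E\Big[\exp\Big(\sum_{\omega_0\cap\Gamma(I)}f-\int_{\Gamma(I)}(e^f-1)\,d\mu_\Phi\Big)\,\Big|\,V_0\Big]\le1 .$$

*Proof.* Adding or deleting an atom whose line is outside $\Gamma(I)$ changes nothing during $I$. Mecke's formula and its converse [12, Theorem 4.1] then give (a). Mecke's formula also gives (b), by the change of variables from a line to its first entrance data. Part (c) is the exponential supermartingale associated with (b) or its time reversal, multiplied by the corresponding factor for the atoms initially in range. ∎

Lines that have already been in range form the *shadow* of the past. We use repeatedly that, if $\mathcal M$ is a compensated sum with jumps at most $b$, then
$$\exp(\theta\mathcal M-\theta^2\langle\mathcal M\rangle)\text{ is a supermartingale for }|\theta|\le1/b.\tag{3}$$

### 2.3. Elementary estimates

If $z\in\Gamma_r(\gamma,I)$ and $|I|\ge r$, then
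$$\int_I(1+|v|+|\dot\gamma_t|)\mathbf 1\{|x+tv-\gamma_t|\le2r\}\,dt\ge r.\tag{4}$$
Indeed, the line either stays within distance $2r$ throughout $I$, or travels a relative distance $r$ there.

**Lemma 1.** *Let $r\ge1$, $\lambda\ge0$, $|I|\ge1$ and $|I'|\ge r$. Then*
$$\int_{\Gamma_1(\gamma,I)}e^{\lambda|v|}d\mu\le C_\lambda\int_I(1+|\dot\gamma_t|)\,dt,$$
$$\int_{\Gamma_1(\gamma,I)\cap\Gamma_r(\gamma',I')}e^{\lambda|v|}d\mu\le Ce^{\lambda^2}r^{d-1}\int_I\int_{I'}\frac{(1+|\dot\gamma_t|)(1+|\dot\gamma'_{t'}|)}{|t-t'|^d}\,dt'\,dt .$$

*Proof.* Integrate (4) over lines. For the second bound, parametrize a line by its positions at times $t$ and $t'$, which gives the Jacobian $|t-t'|^{-d}$, and use $(1+|v|)^2e^{\lambda|v|}\varphi(v)\le Ce^{\lambda^2}$. ∎

The next bound is a Mermin–Wagner type argument based on Galilean invariance.

**Lemma 2.** *For $t\ge1$, $r>0$ and $y\in\mathbb R^d$, we have $\mathbb P(|Q_t-y|\le r)\le C(r/\sqrt t)^{d-1/4}$.*

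*Proof.* Add $w$, with $|w|\le t^{-1/2}$, to all initial velocities. This turns $Q_t$ into $Q_t+wt$. Put $l(v)=\varphi(v-w)/\varphi(v)$ and $\Gamma=\Gamma([0,t])$. On $\sigma(V_0,\omega_0\cap\Gamma)$, the new law has density
$$\Lambda=\frac{\pi(V_0-w)}{\pi(V_0)}\prod_{\omega_0\cap\Gamma}l(v)\,\exp\Big(-\int_\Gamma(l-1)\,d\mu_\Phi\Big).$$
For $a\ge1$, the Cauchy–Schwarz inequality, Proposition 2(c) and Lemma 1 give
$$(\mathbb E\Lambda^a)^2\le C_a\,\mathbb E\exp\int_\Gamma\big(l^{2a}-1-2a(l-1)\big)d\mu_\Phi\le C_a\,\mathbb E\exp\Big(\frac{C_a}t\int_0^t(1+|V_s|)\,ds\Big)\le C_a .$$
By Hölder's inequality,
$$\mathbb P(|Q_t-y|\le r)\le C_a\,\mathbb P(|Q_t-y-wt|\le r)^{1-1/a}.$$
We may assume $r\le\sqrt t$. There are $c(\sqrt t/r)^d$ values of $w$ for which the events on the right are disjoint. Choose the least likely one, and take $a=4d$. ∎

Finally, for $|x|=1$, let $b(x,w)=-\int_0^\infty\nabla\Phi(x+sw)\,ds$. This is the impulse received by an atom that crosses the range in a straight line with relative velocity $w$. We have
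$$\int b\,(-w\cdot x)_+\,dx=0,\qquad\int|b|^2(-w\cdot x)_+\,dx=c_\Phi/|w|.\tag{5}$$
Here $c_\Phi>0$, since otherwise all line integrals of $\Phi$ would vanish.

## 3. Regeneration structure

### 3.1. Separation times

For a large integer $\ell$, let
$$D_\ell=\Big\{(x,v):\ \min_{|t|\le2\ell}|x+tv|\le60+\min\big(|v|^{-1},\sqrt\ell\big)\Big\}.$$
We call $0$ a *separation time* if $|V_0|\le1/\ell$, no atom is in range during $[-\ell,0]$, and no red atom of $\omega_0$ lies in $D_\ell$. This event belongs to $\mathcal F_0$. The definition at other times is obtained by shifting.

**Proposition 3.** *For all small enough $\kappa>0$ and all large $T$, with $\ell=\lfloor\kappa\log T\rfloor$, the interval $[0,T]$ contains an integer separation time with probability at least $1-T^{-100}$.*

This is proved in Section 4. We now describe what can be done at a separation time.

### 3.2. Coupling with a fixed law

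#### Step 1: Resetting the velocity

Let $w_*$ be a large constant. An isolated encounter with relative speed in $[w_*,w_*+1]$ lasts less than $1/4$ and changes $V$ by $-b/M+O(w_*^{-3})$. By (5), there is a rotation-invariant set $\mathcal L$ of entrance data $(x,w)$, of positive measure, on which this change has length in $[4r_*,4.4r_*]$, for some $r_*\asymp1/w_*$.

Let $\lambda_*$ be the law of one such encounter, with entrance time uniform in the first half of a unit interval and with density proportional to $(-w\cdot x)_+$ on $\mathcal L$. The sum of three independent isotropic vectors with lengths in $[4r_*,4.4r_*]$ has a density bounded below on the ball of radius $2r_*$.

Put $B_*=\{|V|\le r_*\}$. From any velocity in $B_*$, there is therefore a law for three encounters in three consecutive unit intervals, with bounded density with respect to $\lambda_*^{\otimes3}$, under which the final velocity is uniform on $B_*$. We call this a *reset*. The speed stays below $1$ during a reset.

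#### Step 2: The reference law

Under $\widetilde{\mathbb P}$, let $V_0$ be uniform on $B_*$, and condition the gas on having no atom in range during $[-\ell,0]$. This law is invariant under $x\mapsto-x$. It has an $\mathcal F_0$-measurable density at most $e^{C\ell}$ with respect to $\mathbb P$.

Given $V_0$, the conditioning forbids a deterministic set $\Gamma^0$ of lines. By Proposition 2(a), it multiplies the law of the future up to time $t$ by at most $\exp\mu_\Phi(\Gamma^0\cap\Gamma([0,t]))$. By Lemma 1, every nonnegative functional $X$ of the future trajectory satisfies
$$\widetilde{\mathbb E}X\le Cr_*^{-d}\,\mathbb E[\mathcal DX],\qquad\mathcal D=\exp\Big(C\int_0^\infty\frac{1+|V_t|}{(1+t)^2}\,dt\Big).\tag{6}$$
Here $C$ does not depend on $\ell$ or $w_*$, and $\mathcal D$ has all moments.

The maximal ergodic inequality gives $\mathbb P(\sup_t|Q_t|/t\ge w)\le Ce^{-cw^2}$. We can thus fix $w_*$ so that
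$$\widetilde{\mathbb P}\big(\sup_t|Q_t|/t\ge w_*/2\big)\le1/32.\tag{7}$$

#### Step 3: Moving to a random location

Put $S=4\ell$. Starting from $|V_0|\le1/\ell$, define a law $\mathbb Q$ on histories during $[0,S]$, which we call *launches*:

- at a uniform time $\varsigma\in\{0,\dots,\ell-1\}$, the velocity is reset to $V'$;
- at time $2\ell$, it is reset to $V''$;
- there is no other encounter.

The variables $\varsigma,V',V''$ are independent. The molecule stays within distance $13$ of the path
$$Y_t=(t\wedge2\ell-\varsigma)_+V'+(t-2\ell)_+V''.$$
Continue $Y$ after time $S$ with the increments of a trajectory of law $\widetilde{\mathbb P}(\cdot\mid V_0=V'')$. Let $h(z)$ be the probability that the line $z$ ever comes within distance $14$ of $Y$.

**Lemma 3.** *For $z=(x,v)\notin D_\ell$, we have $h(z)\le C(1+|v|)/\ell$.*

*Proof.* By (4),
$$h(z)\le C(1+|v|)\int_0^\infty\mathbb E\big[(1+|\dot Y_t|)\mathbf 1\{|Y_t-x-tv|\le28\}\big]\,dt.$$

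For $t\le2\ell$ and $|y|\ge60$, averaging over $V'$ and $\varsigma$ gives $\mathbb P(|Y_t-y|\le28)\le C\ell^{-1}|y|^{1-d}$. Let $a=\min_{0\le t\le2\ell}|x+tv|$. Then
$$\int_0^{2\ell}|x+tv|^{-2}dt\le C\min\big((a|v|)^{-1},\ell a^{-2}\big)\le C,$$
by the definition of $D_\ell$. These times contribute $C/\ell$.

For $t\ge2\ell$, the vector $Y_{2\ell}$ is independent of the later increments. It has length at most $2\ell$ and density at most $C\ell^{-d}$. The remaining contribution is thus at most
$$C\ell^{-d}\Big(\ell+\int_0^\infty\widetilde{\mathbb E}\big[(1+|V_t|)\mathbf 1\{|Q_t-y_t|\le C\ell\}\big]\,dt\Big)$$
for some deterministic points $y_t$. By (6), Hölder's inequality and Lemma 2, the integrand is at most $C\min(1,(\ell/\sqrt t)^{5/2})$. The total is $C\ell^{2-d}\le C/\ell$. ∎

Call the separation time $0$ *regular* if
$$\int_\ell^\infty\frac{1+|V_{-a}|}{a^2}\,da\le\ell^{-1/3}\qquad\text{and}\qquad\sum_{z\in\omega_0\text{ red}}h(z)\le\frac1{32}.\tag{8}$$

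**Lemma 4.** *The probability that $0$ is a separation time but is not regular is at most $e^{-c\ell\sqrt{\log\ell}}$.*

*Proof.* The first condition fails with probability at most $Ce^{-c\ell^{4/3}}$, by the Gaussian tails of time averages.

Apply Proposition 2(c) with $I=(-\infty,0]$ and $f=\theta h\mathbf 1_{D_\ell^c}$, where $\theta=c\ell\sqrt{\log\ell}$. By Lemma 3, we can choose $c$ so that $f\le\lambda(1+|v|)$ with $\lambda^2=\frac1{10}\log\ell$.

At a separation time, all lines of $\Gamma(I)\setminus D_\ell$ belong to $\Gamma((-\infty,-\ell])$. Also, $\sup_t\mathbb E|\dot Y_t|\le C$ by (6). So Lemma 1 and the first condition give
$$\int_{\Gamma(I)}(e^f-1)\,d\mu_\Phi\le C\theta e^{\lambda+\lambda^2}\ell^{-1/3}=o(\theta).$$
Markov's inequality concludes. ∎

#### Step 4: The coupling

**Proposition 4.** *Condition on a past for which $0$ is a regular separation time. There is a set $\mathcal N$ of launches, with $\mathbb Q(\mathcal N^c)\le1/8$, such that the following hold.*

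(a) *The law of the history on $[0,S]$ dominates $e^{-C\ell}\,\mathbb Q(\cdot\cap\mathcal N)$.*

(b) *After a launch in $\mathcal N$, the future can be coupled with $\widetilde{\mathbb P}(\cdot\mid V_0=V'')$ so that the velocities agree up to a time $t_*$, with*
$$\int_{\mathcal N}\mathbb P(t_*<\infty)\,d\mathbb Q\le1/8.$$
*For each of the two systems, $t_*$ is a stopping time of its filtration enlarged by independent variables.*

*Proof.* Let $\mathcal N$ be the set of launches that meet no line of an atom red at time $0$, and whose six atoms are outside the shadow at time $0$. The first requirement fails with probability at most $1/32$, by (8). The second fails with probability at most $C\ell^{-1/3}$, by (8), Lemma 1 and the bounded densities in Step 1.

Each of the six atoms has speed at least $w_*-2$, so its line meets the launch trajectory only during its own passage. By Proposition 2(b), the density of a launch in $\mathcal N$ is the product of six intensities and of the probability that no other blue atom enters. The latter is at least $e^{-C\ell}$. This proves (a).

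At time $S$, the molecule has moved freely for a time at least $\ell$. The blue atoms are Poisson outside the shadow, and the shadow contains $\Gamma^0$. Add independent Poisson *ghost* atoms on the part of the shadow outside $\Gamma^0$. The blue and ghost atoms together have law $\widetilde{\mathbb P}(\cdot\mid V_0=V'')$, and we use them as the reference gas.

The two trajectories agree until the first time $t_*$ at which the molecule meets a ghost or the line of a red atom. This time is determined by the true history and the ghosts. It is also determined by the reference history and the true past at time $S$.

The three ways to have $t_*<\infty$ have the following averaged probabilities:

- meeting an atom red at time $0$: at most $1/32$, by (8);
- meeting one of the six launch atoms: at most $1/32$, by (7);
- meeting a ghost: at most $C\ell^{-1/3}$, by Proposition 2(b), Lemma 1 and (8). ∎

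### 3.3. Proof of Theorem 1

We use the following result of Maxwell and Woodroofe [15] and Peligrad and Utev [16]. Let $(X_j)$ be a stationary ergodic sequence of centered square-integrable variables, with partial sums $S_N$, and suppose that
$$\sum_NN^{-3/2}\,\big\|\mathbb E[S_N\mid X_j,\,j<0]\big\|_2<\infty.$$
Then $S_N$ is the sum of a martingale with stationary ergodic square-integrable increments and of a remainder that is $o(\sqrt N)$ in $L^2$. Moreover, the rescaled partial sums are tight.

We apply this to the coordinates of $X_j=Q_{j+1}-Q_j$. Given $N$, let $T=N^{1/10}$ and $\ell=\lfloor\kappa\log T\rfloor$. Take $\kappa$ so small that the factors $e^{C\ell}$ above are at most $T$. Let $q\ge1/T$ be the constant in Proposition 4(a).

*Conditional means.* Put $K=\log T$, $\beta=1-1/N$, $\bar X_j=X_j\mathbf 1\{|X_j|\le K\}$, and
$$m_j=\mathbb E\Big[\sum_{i\ge0}\beta^i\bar X_{j+i}\,\Big|\,\mathcal F_j\Big].$$
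Let $\mathcal B\in\mathcal F_0$ be the set of pasts given which an integer regular separation time occurs in $[0,T]$ with probability less than $1/2$. By Proposition 3 and Lemma 4, $\mathbb P(\mathcal B)\le3T^{-100}$. Let $\mathcal B_j$ be its shift by $j$, and set
$$Z_j=KN\,\mathbb E\Big[\sum_{i\ge0}\beta^i\mathbf 1_{\mathcal B_{j+i}}\,\Big|\,\mathcal F_j\Big],\qquad\mathsf M=\operatorname{ess\,sup}\,(|m_0|-Z_0)_+\le KN.$$
Then $\beta^jZ_j$ is a supermartingale under both $\mathbb P$ and $\widetilde{\mathbb P}$. We have $\|Z_0\|_2\le1$ and $\widetilde{\mathbb E}Z_0\le1$. On $\mathcal B$, we have $|m_0|\le Z_0$.

Suppose that $0$ is a regular separation time, and let $\tilde m(V'')=\widetilde{\mathbb E}[m_0\mid V_0=V'']$. By symmetry, $\int\tilde m\,d\mathbb Q=0$. Therefore
$$\Big|\int_{\mathcal N}\tilde m\,d\mathbb Q\Big|\le\mathsf M/8+1.$$
Now stop both systems of Proposition 4(b) at $\lceil t_*\rceil$, and use $|m_j|\le\mathsf M+Z_j$ in each. This gives
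$$\int_{\mathcal N}|m_S-\tilde m|\,d\mathbb Q\le2K+\mathsf M/4+1+\int_{\mathcal N}Z_S\,d\mathbb Q.$$
The rest of the law of the history on $[0,S]$ has mass at most $1-7q/8$, and there we use $|m_S|\le\mathsf M+Z_S$. Altogether,
$$|m_0|\le K(S+4)+(1-q/2)\mathsf M+Z_0 .$$

For a past outside $\mathcal B$, stop at the first integer regular separation time or at $\lfloor T\rfloor$, whichever comes first. Using the last bound in the first case, we get
$$\mathsf M\le K(T+S+4)+(1-q/4)\mathsf M.$$
Hence $\|m_0\|_2\le\mathsf M+1\le CT^3$.

Since $\mathbb E[\bar X_j\mid\mathcal F_0]=\mathbb E[m_j-\beta m_{j+1}\mid\mathcal F_0]$ and $\|X_0-\bar X_0\|_2\le Ce^{-cK^2}$, we obtain
$$\|\mathbb E[Q_N\mid\mathcal F_0]\|_2\le3\|m_0\|_2+1\le CN^{3/10}.\tag{9}$$

*Ergodicity.* Let $f$ be a bounded, strictly shift-invariant function of $(X_j)_{j\ge0}$. By the ergodic theorem, $f$ almost surely equals a function $f_0$ of the past. At a regular separation time, Proposition 4 implies that $f$ takes the value $f_0$ with $\widetilde{\mathbb P}$-probability at least $3/4$. Only one value can have this property. Such a time occurs in $[0,T]$ with probability tending to $1$, so $f$ is almost surely constant.

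*Conclusion.* The martingale approximation and tightness give the invariance principle along integer times. The interpolation error is negligible because $\int_0^1|V_t|\,dt\in L^2$. Rotation invariance makes the covariance equal to $\sigma^2I$. Lemma 2 gives $\mathbb P(|Q_t|\le\delta\sqrt t)\le C\delta^2$, so $\sigma>0$. ∎

## 4. Estimates on the separation times

### 4.1. Overview, parameters and conventions

This section proves Proposition 3. After some a priori bounds (Step 1), we show that a fast molecule slows down (Step 2). We deduce that fast atoms make isolated passages (Step 3). These passages equilibrate the velocity of the molecule (Step 4), and stationarity then equilibrates its position.

We set
$$k=\sqrt{\log T},\qquad n=\frac{k^2}{\log k},\qquad w_0=C_0\sqrt{\log k},\qquad L=k^{10},\qquad u=\epsilon k,\qquad U=100u,$$
where $C_0$ is large and $0<\epsilon\le10^{-4}$ is fixed. It is essential that $n=o(k^2)$.

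A statement holds *with high probability* (w.h.p.) if, for every $A$, it holds with probability at least $1-T^{-A}$ for large $T$. Constants may depend on $A$ and $\epsilon$. Until the last subsection, histories, colors and shadows refer to the time window $[-T,2T]$.

### 4.2. Step 1: A priori bounds

**Lemma 5.** *W.h.p., the following hold for all times $t$ and integers $j$ in $[-2T,3T]$.*

(i) *We have $|V_t|\le Ck$. At most $Cn$ atoms are within distance $2$ of the molecule, and at most $r^{d+1}$ are within distance $r$, for $k^2\le r\le T$. The atoms within distance $k^{40}$ with speed at least $w_0$ satisfy $\sum|v|^2\le Ck^2$.*

(ii) *Cut $[j,j+2k^2]$ into slots of length $1/k$. Let $\xi_i$ be the number of atoms entering the range in slot $i$ for the first time since $j$. Then*
$$\sum_i\xi_i\le Ck^3,\qquad\sum_{i\le2k^{1.9}}\xi_i\le Cn,\qquad\sum_i\xi_i^2\le Cn^2.$$

(iii) *Fix $C'$. Let $\gamma$ be any $C^1$ path on $[j,j+k^2]$ that starts at $Q_j$, has speed at most $C'k$, and whose velocity has total variation at most $C'k^2$. At most $Cn$ of the atoms red at time $j$ have lines coming within distance $1$ of $\gamma$ after time $j+k^{0.9}$.*

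*Proof.* (i) By stationarity, $\mathbb E\sup_{[-2T,3T]}f\le\mathbb Ef+5T\,\mathbb E|\dot f|$ for a smooth positive function $f$ of the state. Apply this to $e^{M|V|^2/8}$, and to the exponentials of smooth versions of the following sums:

- $\frac12\log k$ times the number of atoms within distance $2$;
- the number of atoms within distance $r$, for dyadic $r$;
- $\frac18\sum|v|^2$ over the last set of atoms in (i).

For these three, $\mathbb Ef^2$ is at most $e^{Ck}$, $e^{Cr^d}$ and $C$ respectively, if $C_0$ is large. Bound $\mathbb E|\dot f|$ by the Cauchy–Schwarz inequality, and use Markov's inequality.

(ii) While $|V|\le Ck$, the $\xi_i$ are dominated by independent Poisson variables with bounded mean. The first two bounds are then Poisson tail bounds. An exponential moment with parameter $\frac1{20}\log k$ gives $\sum\xi_i\mathbf 1\{\xi_i>k^{0.1}\}\le Cn$ w.h.p., and the third bound follows.

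(iii) We use a covering argument, as for greedy lattice animals [6]. Cut $\gamma$ into $Ck^{1.8}$ pieces, each with duration and velocity variation at most $k^{0.2}$. On each piece, $\gamma$ is within $k^{0.4}$ of its chord. The paths can therefore be covered by $e^{k^{1.9}}$ uniform balls of radius $Ck^{0.4}$, centered at paths of the same family.

Fix a center. By Lemma 1, the shadow lines at time $j$ that come within distance $Ck^{0.4}$ of it after time $j+k^{0.9}$ have measure at most
$$Ck^2\,k^{0.4(d-1)}\,k^{0.9(2-d)}\le Ck^{1.9}.$$
Apply Proposition 2(c) backward from time $j$, with $f=\frac1{20}\log k$ on the lines that come this close. On (i), more than $Cn$ red atoms lie on them with probability at most $\exp(C''k^{1.95}-Ck^2/20)$. A union bound concludes. ∎

Denote by $\mathcal G$ the event of Lemma 5.

### 4.3. Step 2: A fast molecule slows down

Here we use the filtration that reveals the red atoms and all blue atoms with speed above $w_0$.

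**Proposition 5.** *Let $S_0\le2T-k^4$ be a stopping time with $|V_{S_0}|>2u$. There is an event $\mathcal E$, of conditional probability at most $T^{-c}$, such that on $\mathcal G\setminus\mathcal E$ the speed comes down to $2u$ before time $S_0+k^4$, without exceeding $|V_{S_0}|+u$. The event $\mathcal E$ is determined at the earlier of these two times.*

*Proof.* Put $s=|V_{S_0}|$. We find $\delta\ge ck$ and $\Delta\le u$ such that, within time $Ck^3$, the speed leaves $[s-\delta,s+\Delta]$ through its lower end. Repeating this a bounded number of times proves the proposition.

The construction below is stopped if the bounds of Lemma 5(i) on $V$ or on atoms faster than $w_0$ fail. The martingale estimates then hold without restriction to $\mathcal G$. Pathwise estimates are made on $\mathcal G$.

*A free band.* Let $\mathcal A$ be the set of atoms that, at time $S_0$, are within distance $k^{40}$ and have speed at least $u/4$. It has at most $m_0=O(1)$ elements. Atoms farther away cannot reach the molecule in the time considered.

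Let $\Delta=C_3\delta$, with $C_3$ a large constant. By the pigeonhole principle, we can choose $\delta\in[ck,u/C_3]$ so that no atom of $\mathcal A$ has speed in $(s+\delta,s+2\Delta)$.

*Blocks.* We run at most $C_2k$ consecutive blocks, and stop when the speed leaves $[s-\delta,s+\Delta]$. We check below that atoms outside $\mathcal A$ keep a speed below $u/2$.

Let a block start at time $S$, and take $C_1\ge10$ with $m_0/C_1^2\le M/8$. Again by the pigeonhole principle, choose $\eta$ with
$$ck\le\eta\le\frac{\delta}{2(C_1+\sqrt M)}$$
such that no atom of $\mathcal A$ has $|v-V_S|\in(\eta/C_1,C_1\eta)$. The atoms with $|v-V_S|\le\eta/C_1$ form the *cluster*. Its energy in the moving frame is
$$\mathcal E'=\tfrac M2|V-V_S|^2+\sum_{\rm cluster}\big(\tfrac12|v_i-V_S|^2+\Phi(q_i-Q)\big).$$
Initially, $\mathcal E'\le M\eta^2/8$. The block ends at time $S+k^2$, or *early* if $\mathcal E'$ reaches $M\eta^2/4$. During the block, $|V-V_S|\le\eta$, and cluster atoms satisfy $|v_i-V_S|\le\sqrt M\eta$.

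Every other atom has a relative velocity with a component at least $8\eta$ in a fixed direction. It is therefore in range only during a period of length $C/k$, and its velocity changes by at most $C/k$. It enters only once: the acceleration of the molecule is $O(n)=o(k^2)$, so the squared distance is convex during that period. The same applies to the line of any blue atom with speed at most $w_0$.

Over $C_2k$ blocks, these velocity changes add up to $O(1)$. This gives the claim about atoms outside $\mathcal A$.

*Exceptional atoms.* By Lemma 5(ii), the total variation of $V$ in a block is at most $Ck^2$. So (i)–(iii) show that at most $Cn$ atoms met in the block are red at time $S$.

Call an atom met in the block *exceptional* if it is red at time $S$, has speed above $w_0$, or enters during the last $C/k$ time units. Call the others *ordinary*. There are at most $Cn$ exceptional atoms, and they satisfy
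$$\sum(1+|v_i|)\le Cnw_0+Ck^2/w_0=o(k^2).\tag{10}$$

Let $\nu_t$ be the number of atoms in range. An ordinary atom entering at time $t_i$ receives the impulse
$$b_i+O\Big(k^{-2}\int_{t_i}^{t_i+C/k}(1+\nu_t)\,dt\Big),$$
where $b_i$ is the function $b$ evaluated at its entrance data. Adding $Cn$ atoms to the slot counts changes their Euclidean norm by at most $Cn$. So Lemma 5(ii) gives
$$\sum_{\rm ordinary}\int_{t_i}^{t_i+C/k}(1+\nu_t)\,dt\le Cn^2/k.\tag{11}$$

*Energy balance in a block.* Let $E_t$ be the kinetic energy gained during $[S,t]$ by the atoms outside $\mathcal A$. Note that $d\mathcal E'=(V-V_S)\cdot F\,dt$, where $F$ is the force exerted on the molecule by the atoms outside the cluster. By (10) and (11),
$$E_t=\sum\big(v_i\cdot b_i+\tfrac12|b_i|^2\big)+o(k),\qquad\mathcal E'_t-\mathcal E'_S=-\sum(V_{t_i}-V_S)\cdot b_i+o(k^2).$$
Both sums run over the blue atoms with speed at most $w_0$ that enter during $(S,t]$.

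We compute the compensators with Proposition 2(b) and (5). By Lemma 1, the shadow lines met in the block have measure at most $Ck^{1.9}$; to see this, split the block at time $S+k^{0.9}$. Their effect on the two compensators is $o(k)$ and $o(k^2)$ respectively. Hence
$$E_t\ge\mathcal M_t+c\,\frac{t-S}k-o(k),\qquad\mathcal E'_t-\mathcal E'_S=\mathcal M'_t+o(k^2).\tag{12}$$
Here $\mathcal M$ and $\mathcal M'$ are martingales with bounded jumps, and
$$\langle\mathcal M\rangle_t\le C(t-S)/k,\qquad\langle\mathcal M'\rangle_t\le Ck(t-S).$$
An early end requires $|\mathcal M'|\ge ck^2$. By (3), this has conditional probability at most $e^{-ck}$.

*Conclusion.* Concatenate the blocks, and apply (3) to $\mathcal M$. Outside an event of conditional probability $e^{-ck^2}$, fewer than $C_2k/2$ blocks end early, and the energy gained since $S_0$ by atoms outside $\mathcal A$ is at all times at least
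$$c\,(t-S_0)/k-k\delta-o(k^2).\tag{13}$$

The potential energy is $O(n)$, and the kinetic energy of the molecule and of $\mathcal A$ is at most $Ck^2$. If all $C_2k$ blocks were completed, then $t-S_0\ge C_2k^3/2$, and (13) would contradict conservation of energy for large $C_2$. So the speed leaves the band.

Suppose that it leaves through the upper end. The molecule has then gained an energy at least $MuC_3\delta$.

Atoms of $\mathcal A$ with initial speed above $s+2\Delta$ never join a cluster, so their speeds change by $O(1)$. The other atoms of $\mathcal A$ start with speed at most $s+\delta$, and have speed at least $s-2\delta$ whenever they belong to a cluster. Each of them thus loses a speed at most $3\delta+O(1)$. In total, $\mathcal A$ loses an energy at most $Cm_0k\delta$.

Together with (13), this contradicts conservation of energy for large $C_3$. ∎

### 4.4. Step 3: Isolated passages

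An *alarm* is a time at which $|V|>4u$. An atom is *fast* if its speed is at least $U/8$. An *incident* is an alarm, or a time at which a fast atom is in range.

**Proposition 6.** *W.h.p., the following hold.*

(a) *We have $|Q_{t'}-Q_t|\le5u(t'-t)$ whenever $t'-t\ge L$ in the window.*

(b) *The times of $[0,T]$ within distance $3L$ of an incident have measure at most $T^{1-c}$.*

(c) *Consider the entrances of fast atoms, at times $t\in[0,T]$ with $|V_t|\le2u$ and no incident in $[t-L,t)$. Give each a weight in $[0,T^{0.1}]$, determined by the line of the atom and the past of the molecule. Let $\Sigma$ be the total weight. Those followed within time $2L$ by an alarm, or by the entrance of another fast atom, have total weight at most $T^{-c}\Sigma+T^{1/2}$.*

*Proof.* Start a *trial* whenever the speed is at least $3u$ and no trial is in progress. End it when the speed reaches $2u$, or after time $k^4$. Call it *unlucky* if the event $\mathcal E$ of Proposition 5 occurs.

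On $\mathcal G$, at most $Ck$ trials start per unit time. An alarm can occur only during the first trial, an unlucky trial, or the trial following an unlucky one.

Each trial is unlucky with conditional probability at most $T^{-c}$. So, w.h.p., every interval of length $L$ contains $O(1)$ unlucky trials, and the whole window contains at most $T^{1-c/2}$. The first fact gives (a).

Suppose that a fast atom is in range at time $t$, and that there is no alarm in $[t-L,t]$. Follow it backward. It entered at most $C/k$ earlier, with speed at least $12u$. By (a) and the convexity noted in Step 2, its line was never in range before. It was therefore blue when it entered. Blue atoms with speed at least $12u$ enter at rate at most $Ce^{-u^2}$. With (3), this gives (b).

In (c), no trial is in progress at the entrance time. The first subsequent event of the stated kind therefore requires a new unlucky trial, or the entrance of a blue atom with speed at least $12u$.

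Count each of these with the total weight of the entrances in the preceding $2L$ time units. This factor is predictable and at most $3T^{0.1}$. The compensators are at most $Ck^{11}T^{-c}\Sigma$. For the trials we use the filtration of Step 2, and for the entrances the ordinary filtration. Now (3) gives (c). ∎

The time-reversed statements hold too. Applying (b) with $\epsilon/4$ in place of $\epsilon$ shows that, w.h.p.,
$$|\{t\in[0,T]:|V_t|>u\}|\le T^{1-c}.\tag{14}$$

### 4.5. Step 4: Equilibration of the velocity

Write $\langle f\rangle=T^{-1}\int_0^Tf(V_t,\omega_t)\,dt$. Call a function $G(\omega)$ *$c_1$-admissible* if:

- it depends only on atoms with speed at most $U/4$, and is $C^1$ in their coordinates;
- $|G|+\sum_i|\nabla_{x_i,v_i}G|\le T^{c_1}$ on all configurations within distance $1$, atom by atom, of those allowed by Lemma 5(i).

**Proposition 7.** *For every $A$, there is $c_1>0$ with the following property. Let $G$ be $c_1$-admissible. Let $g$ be smooth, with derivatives of order at most $3$ bounded by $k^C(1+|V|)^2$. Then, with probability at least $1-T^{-A}$,*
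$$\big|\langle g(V)G\rangle-\pi(g)\langle G\rangle\big|\le T^{-c_1}.$$

*Proof.* We use Stein's equation. Let $P_t$ be the Ornstein–Uhlenbeck semigroup preserving $\pi$, and put $f_j=-M^{-1}\int_0^\infty e^{-t}P_t\partial_jg\,dt$. Then
$$g-\pi(g)=\sum_j(\partial_jf_j-MV_jf_j).$$
By (14), we may multiply each $f_j$ by a cutoff supported in $|V|\le1.5u$. By symmetry, it then suffices to bound $\langle(\partial_1f-MV_1f)G\rangle$, for $f$ supported in that ball with $\|f\|_{C^2}\le k^C$.

*Grazing atoms.* Let $\tau=T^{-c'}$, with $c'$ small, and put
$$\delta=\tau^2U^2/8,\qquad J=\tau\delta^{p-1}.$$
Let $\zeta$ be the state of the molecule and of the atoms with speed below $U/2$. Let $F$ be the force that these atoms exert on the molecule, so that $|F|\le Cn$.

Add one more atom $z$, with relative position $y$ and relative velocity $w$. Let $\Theta$ be the time-$\tau$ flow of $(z,\zeta)$. Let $\Theta_0$ be the same flow with the interaction between $z$ and the molecule switched off.

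Let $\chi(y,w)$ be a probability density, obtained by rescaling a fixed smooth bump, supported on
$$|y-(1-\delta)e_1+\tau Ue_2|\le\tau^2,\qquad|w-2Ue_2|\le\tau.$$
Under $\Theta_0$, the relative position is $y(s)=y+sw-R(s)$, where $R(s)=Fs^2/(2M)+O(nk\tau^3)$ does not depend on $z$.

Since $n=o(U^2)$, such an atom starts and ends out of range. In between, it enters the range within distance $O(\tau U)$ of $e_1$, and reaches depth $\delta(1+o(1))$. This remains true for any motion of the molecule with acceleration $O(n)$. Put
$$\mathbf J=-\int_0^\tau\nabla\Phi(y(s))\,ds,\qquad\mathbf K=-\int_0^\tau s\,\nabla\Phi(y(s))\,ds.$$
Let $\alpha(F)$ be the first coordinate of $\int\chi\mathbf J\,dy\,dw$, computed with $R(s)=Fs^2/(2M)$. By (2),
$$|\alpha|\asymp J,\qquad|\nabla\alpha|\le CJ,\qquad\int\chi\mathbf J\,dy\,dw=\alpha(F)\big(e_1+O(\tau k^C)\big).\tag{15}$$

Define
$$\Psi(z,\zeta)=\frac{\chi(y,w)f(V)G}{\rho\varphi(v)\alpha(F)},\qquad I_+(\zeta)=\int\Psi\,d\mu,\qquad I_-(\zeta)=\int\Psi\circ\Theta^{-1}\circ\Theta_0\,d\mu,$$
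where the integrals are over $z$. We claim that
$$I_--I_+=M^{-1}(\partial_1f-MV_1f)G+O(\tau^{1/2}T^{c_1}).\tag{16}$$

By Gronwall's lemma and (2), the map $\Theta^{-1}\Theta_0$ changes

- $v$ by $-\mathbf J$ and $V$ by $\mathbf J/M$, up to $O(nJ\tau^2)$;
- the position of $z$ by $\mathbf K$ and $Q$ by $-\mathbf K/M$, up to $O(nJ\tau^3)$;
- the coordinates of the other atoms by $O(J\tau^2)$.

The resulting change in $\chi$ is, to first order,
$$(1+1/M)(\mathbf K\cdot\nabla_y-\mathbf J\cdot\nabla_w)\chi.$$
Its integral vanishes, because $\nabla_y\cdot\mathbf K=\nabla_w\cdot\mathbf J$. The remainder has integral $O(nJ\tau+J^2/\tau^2)$, and $J\le k^C\tau^5$.

The factor $f$ changes by $M^{-1}\mathbf J\cdot\nabla f$, and $1/\varphi(v)$ is multiplied by $1-v\cdot\mathbf J$, up to errors $O(J\tau k^C)$. The factors $G$ and $1/\alpha(F)$ change by $O(J\tau T^{c_1})$ and by a relative amount $O(nJ\tau)$.

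Finally, $v\cdot\mathbf J=V\cdot\mathbf J+O(n\tau J)$, since $\int_0^\tau\dot y\cdot\nabla\Phi(y(s))\,ds=0$. Together with (15), these estimates give (16).

*Counting forward and backward.* Put $t_j=j\tau$, and consider the steps $[t_j,t_{j+1}]\subset[0,T]$.

Let $\Sigma_+$ be the sum of $\Psi(z_{t_j},\zeta_{t_j})$ over blue atoms $z$ that enter during a step $j$, with no incident between $t_j-L$ and their entrance. We use the filtration that reveals all atoms with speed below $U/2$. We also include the predictable condition that $\zeta_{t_j}$ satisfies Lemma 5(i). The summands are then predictable, and are at most $\tau^{-3d}J^{-1}T^{0.01}$ if $c_1$ is small.

Call a step *calm* if there is no incident within time $L$ of it. In a calm step, Proposition 6(a) shows that no line in the support of $\Psi$ lies in the shadow. The compensator of $\Sigma_+$ in that step is therefore exactly $I_+(\zeta_{t_j})$. In any other step, it is $O(k^CT^{c_1}/J)$.

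Define $\Sigma_-$ in the same way for the reversed process. Its summands are $\Psi\circ\Theta^{-1}(z_{t_{j+1}},\zeta_{t_{j+1}})$, over atoms leaving the range for the last time. In a calm step, $\zeta_{t_{j+1}}=\Theta_0\zeta_{t_j}$. Since free motion preserves $\mu$, the backward compensator in that step is $I_-(\zeta_{t_j})$.

A passage with no other incident within time $2L$ contributes the *same* term to $\Sigma_+$ and to $\Sigma_-$. To bound the other passages, apply Proposition 6(c) and its time reversal with weights $\chi/\varphi(v)$, whose total is $O(T/\tau)$ w.h.p. This gives
$$|\Sigma_+-\Sigma_-|\le k^CT^{c_1}J^{-1}\,T^{1-c}/\tau.$$
By (3), each of the two sums differs from its compensator by at most $\tau^{-3d}J^{-1}T^{0.7}$, w.h.p. By Proposition 6(b), the fraction of steps that are not calm is at most $2T^{-c}$. Hence
$$\Big|\frac\tau T\sum_j(I_--I_+)(\zeta_{t_j})\Big|\le\frac{k^CT^{c_1-c}+\tau^{-3d}T^{-0.3}}J.$$
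Choose $c'$ small and then $c_1$ smaller. By (16), the average of $(\partial_1f-MV_1f)G$ over the times $t_j$ is $O(T^{-2c_1})$. This average differs from the time average by $O(\tau k^CT^{c_1})$, which completes the proof. ∎

### 4.6. Conclusion: Proof of Proposition 3

Fix $A=200$ and the corresponding $c_1$. Let $\kappa$ be small, $\ell=\lfloor\kappa\log T\rfloor$, and $R=T^{\sqrt\kappa}$.

Let $D^+$ be defined like $D_\ell$, with $3\ell$ in place of $2\ell$ and $63$ in place of $60$. Since $d\ge3$, we have
$$\mu(D^+)\le C\int\big(a(v)^d+\ell|v|a(v)^{d-1}\big)\varphi(v)\,dv\le C\ell,\qquad a(v)=63+\min(|v|^{-1},\sqrt\ell).$$
By mollification, choose a smooth function $0\le\psi\le1$ that equals $1$ on $D^+\cap\{|v|\le U/8\}$ and is supported in $\{|x|\le k^4,\ |v|\le U/4\}$. We can arrange that $\int\psi\,d\mu\le C\ell$, and that its first two derivatives are at most $k^C$.

Let $\vartheta$ be a smooth cutoff equal to $1$ for $|v|\le U/8$ and to $0$ for $|v|\ge U/4$. Put
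$$\Xi=\prod_i\big(1-\psi(x_i,v_i)\big),\qquad\mathcal U=\sum_i\Phi(x_i)\vartheta(v_i).$$
Write $\omega+ae_1$ for the configuration with all positions shifted by $ae_1$, and set
$$\bar\Xi=\frac1R\int_0^R\Xi(\omega+ae_1)\,da,\qquad H=\int_0^R\Big(1-\frac aR\Big)\Xi(\omega+ae_1)\,da,\qquad G=e^{\mathcal U}H.$$
Let $\partial^{(j)}=\sum_i\partial/\partial x_{i,j}$, so that $\partial^{(1)}H=\bar\Xi-\Xi$. Let
$$G'=\sum_i\big(v_i\cdot\nabla_{x_i}G-\nabla\Phi(x_i)\cdot\nabla_{v_i}G\big).$$
Since $e^{Cn}=T^{o(1)}$, the functions $\Xi$, $G$, $G'$ and $\partial^{(j)}G$ are bounded, together with their gradients, by $T^{C\sqrt\kappa}$. They are $c_1$-admissible for small $\kappa$.

Outside incidents, $M\dot V_1=\partial^{(1)}\mathcal U$. At all times,
$$\frac d{dt}(V_1G)=\dot V_1G+V_1G'-\sum_jV_1V_j\,\partial^{(j)}G.$$
The time average of the left side is at most $T^{-1/2}$. Apply Proposition 7 with $g=V_1$ and $g=V_1V_j$, and use Proposition 6(b). We obtain
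$$\big\langle e^{\mathcal U}(\Xi-\bar\Xi)\big\rangle=\big\langle G\,\partial^{(1)}\mathcal U-\partial^{(1)}G\big\rangle=O(T^{-c_2}),\tag{17}$$
where $c_2>0$ does not depend on small $\kappa$.

At a fixed time, consider translates of $\Xi$ at mutual distance at least $3k^4$ and away from the molecule. They are independent, and each has mean $e^{-\int\psi\,d\mu}\ge T^{-C\kappa}$. For small $\kappa$, their number $R/(3k^4)$ is much larger than $T^{2C\kappa}$. Hoeffding's inequality therefore gives $\bar\Xi\ge T^{-C\kappa}/4$ w.h.p.

By stationarity and Markov's inequality, this holds w.h.p. for at least half of the times in $[0,T]$. Since $|\mathcal U|\le Cn$, (17) yields $\langle\Xi\rangle\ge T^{-C\kappa}$, with a larger $C$.

Now apply Proposition 7 to $\Xi$ and to a bump $g$ supported in $|V|\le1/\ell$, with $\pi(g)\ge c\ell^{-d}$. We find a set of times in $[0,T]$, of measure at least $T^{1-C\kappa}$, at which $|V|\le1/\ell$ and $D^+$ contains no atom with speed at most $U/8$.

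For small $\kappa$, Proposition 6(b) allows us to choose such a time $t\le T-1$ at distance more than $3L$ from all incidents. The molecule then moves freely during $[t-\ell-1,t+1]$. At time $j=\lceil t\rceil$, the set $D_\ell$ contains no atom with speed at most $U/8$.

It remains to exclude fast red atoms from $D_\ell$, now with colors referring to the infinite past. By stationarity and a union bound, Proposition 6(a) holds w.h.p. throughout $[-T^{300},T]$.

Consider a fast red atom that was last in range at time $j-a$, with $a\le T^{300}$. Then $a\ge L$. For $|s|\le2\ell$, its line at time $j+s$ is at distance at least
$$12u(a-2\ell)-5ua-1$$
from $Q_j$. So it does not lie in $D_\ell$.

For older atoms, Proposition 2(b) in reversed time and Lemma 1 bound their expected number in $D_\ell$ by $\ell^CT^{-300}$ at each integer time. A union bound over $j\le T$ excludes them.

Thus $j$ is a separation time, outside an event of probability at most $T^{-100}$. This proves Proposition 3, and with it Theorem 1. ∎
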